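# On Penalty Methods for Multi-Item Pricing: An Approximation Scheme for Every Matroid Buyer

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study revenue-optimal selling to a buyer whose item values are independent and whose demand is constrained by a matroid. We give a randomized polynomial-time approximation scheme for every matroid, accessed through an independence oracle, and for arbitrary finitely supported value distributions. No scheme that lists its lotteries can achieve this: even for a partition matroid with identically distributed values, 95% of the optimal revenue requires $2^{\Omega(n)}$ menu entries. Our approach treats pricing as a bilevel problem and, following the penalty method, reads the buyer's response from finite differences of value functions. These functions concentrate even when the response does not. We use this to replace the exponentially many incentive constraints by a polynomial-size relaxation whose variables are quotas on allocation probabilities.

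## 1 Introduction

Pricing several items for one buyer is a basic problem in mechanism design. The buyer has independent random values $v_1,\dots,v_n\ge0$. Her value for a set is the largest total value of a subset that is independent in a given matroid. This models, for example, a buyer who wants at most a prescribed number of items from each category. With $P$ denoting the matroid polytope, the seller solves

$$
\mathrm{Rev}:=\max_{M}\ \mathbb E[p_M(v)]\qquad\text{s.t.}\quad (x_M(v),p_M(v))\in\arg\max_{(x,p)\in M}\ \langle x,v\rangle-p. \tag{P}
$$

Here a *menu* $M$ is a compact subset of $P\times\mathbb R_+$ containing $(0,0)$. An entry $(x,p)$ is a lottery with marginals $x$, sold at price $p$.

Exact optimization is intractable [DDT14, CDO+15], and simple mechanisms earn a constant fraction of the optimum [RW15, CM16, CZ17]. Kothari, Mohan, Schvartzman, Singla and Weinberg [KMS+19] gave a quasi-polynomial-time approximation scheme for the unit-demand buyer, whose matroid has rank one. They asked whether polynomial time is possible, and whether even subexponential time is possible for richer valuations. They also asked how large a near-optimal menu must be for such valuations, extending a question of [BGN17].

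The goal of this paper is to settle both the computational question and the menu-size question for the class of matroid buyers.

### 1.1 Overview of Main Results

The two questions have opposite answers.

**Theorem 1.1.** *For every fixed $\epsilon>0$ there is a randomized polynomial-time algorithm with the following guarantee. Given a matroid by an independence oracle and $n$ explicitly listed value distributions, it outputs, with probability at least $2/3$, a menu with revenue at least $(1-\epsilon)\mathrm{Rev}$ under every tie-breaking rule. The menu is described implicitly, and a best response to it can be computed in polynomial time.*

**Theorem 1.2.** *For every sufficiently large multiple $n$ of three, there is a partition matroid on $n$ items with i.i.d. three-point values for which every menu with at most $e^{n/120000}$ entries earns less than $0.95\,\mathrm{Rev}$. This holds even if entries may be lotteries over arbitrary sets of items.*

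Thus general matroids cannot be handled by searching over short menus.

**Landscape Analysis.** Our starting point is the view of the penalty method developed by Kwon, Kwon, Wright and Nowak [KKWN24]. They add $\sigma$ times the leader's objective to the follower's objective and study the difference quotient of the optimal value. For (P), this gives

$$
l_M(v,\sigma):=\max_{(x,p)\in M}\ \langle x,v\rangle-p+\sigma p,\qquad
\psi_\sigma(M,v):=\frac{l_M(v,\sigma)-l_M(v,0)}{\sigma}.
$$

Our lower level is bilinear, so their error-bound theorems do not apply. What carries over is the principle of extracting the follower's response from differences of optimal values.

We use this principle twice. A difference in $\sigma$ gives a Lipschitz substitute for the payment. A difference in $v_i$ bounds the probability of receiving item $i$. The second difference concentrates over the buyer's many small values, which yields a *quota* for item $i$ that does not depend on those values. The main step (Proposition 3.5) shows that, after a small perturbation, the quotas of several random items are attainable simultaneously. Granting the quotas therefore creates almost no new profitable deviations.

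**Algorithm.** We solve a linear program that assigns quotas to polynomially many coarse types and imposes incentive compatibility on average. We round its solution by averaging over a bounded number of item classes. Lastly, we discount all prices by the factor $1-\sigma$.

### 1.2 Related Work

**Approximately Optimal Mechanisms.** Constant-factor guarantees go back to [CHK07] for unit-demand buyers and [BILW20] for additive buyers; see [JL26, Hua26] for recent work on these constants. They extend to constrained and subadditive buyers [RW15, CM16, CZ17], with algorithmic versions in [COZ22]. Approximation schemes appear in [DW12] under symmetry and in [Rub16] for the best partition mechanism. The closest work is [KMS+19]. Our treatment of very large values (Proposition 2.1) follows the ideas of [BGN17, KMS+19], and our averaging step follows the use of symmetry in [DW12].

**Menu Size.** For an additive buyer, [BGN17] prove an exponential lower bound when the allowed loss is $1/n$. Communication lower bounds for correlated or combinatorial valuations appear in [RZ21]. Theorem 1.2 has constant loss, i.i.d. scalar values, and a known partition constraint.

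**Penalty Methods and Other Tools.** In pricing, the penalty amounts to a proportional discount. Lemma 3.1 is accordingly the value-function form of the known "nudge" argument [CHK07, DW12, RW15]. We also borrow the sampling argument of [KKT95], the energy increment of [FK99], and regularity for bounded VC dimension [LS10, FPS19]. The perturbation in Proposition 3.5 is modeled on the Baire-category proof that convex functions are generically differentiable. We prove the versions we need.

## 2 Preliminaries

**Assumption 1.** The values are independent, with finite supports and rational data listed explicitly. The matroid has no loops, and $\mathrm{Rev}>0$.

The last sentence loses no generality. Neither does formulation (P). Removing the items a type does not use preserves her utility and makes misreports no more attractive, and negative prices can be removed by raising all prices equally. Since there are finitely many types, some finite menu is optimal.

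**Matroid Polytopes.** Let $\mathrm{rk}$ be the rank function. Define the norm $\|z\|:=\max_{x\in P}\sum_i x_i|z_i|$, which is at most the $\ell_1$ norm $|z|_1$. For $Y\ge0$, the *vector rank* is

$$
\rho(Y):=\max\{|x|_1:x\in P,\ x\le Y\}=\min_{S\subseteq[n]}\Big\{\mathrm{rk}(S)+\sum_{i\notin S}Y_i\Big\}.\tag{1}
$$

We use the following standard polymatroid facts [Edm70]. The function $\rho$ is concave, nondecreasing and 1-Lipschitz in $\ell_1$. It satisfies $\rho(1_S)=\mathrm{rk}(S)$ and is unchanged by truncating coordinates at one. It has diminishing returns: $\rho(Y+Z)-\rho(Y)$ is nonincreasing in $Y$ for $Z\ge0$. For $x\in P$ and $Q,v\ge0$, the greedy algorithm gives

$$
\Lambda(x,Q;v):=\max_{\substack{0\le x'\le Q\\ x+x'\in P}}\langle x',v\rangle=\int_0^\infty\big[\rho(x+Q1_{\{v>a\}})-|x|_1\big]\,da.\tag{2}
$$

In particular, $\|v\|=\int_0^\infty \mathrm{rk}\{i:v_i>a\}\,da$. Separation over $P$, minimization in (1), and decomposition of a point of $P$ into independent sets all take polynomial time [GLS88].

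**Definition 1.** A *tariff* $(x,Q,p)$ is the set of entries $\{(x+x',p):0\le x'\le Q,\ x+x'\in P\}$.

Our menus are unions of polynomially many tariffs, so (2) gives best responses in polynomial time.

**The Core Problem.** Most of the paper concerns the following bounded problem.

**Assumption 2.** We have $v\in[0,1]^n$ and $\mathbb E\|v\|\le1$, and we are given weights $r_i\ge0$ with $\sum_i r_i\le1$.

For a menu $M$ whose allocations are all at most $y\in[0,1]^n$, put

$$
\mathcal J(M,y):=\mathbb E\,p_M(v)+\sum_i r_i(1-y_i),\qquad \mathrm{OP}:=\max_{M,y}\mathcal J(M,y).
$$

The second term represents revenue from rare, very large values.

**Proposition 2.1.** *Theorem 1.1 follows if, for each fixed $\sigma$, one can compute under Assumption 2, in polynomial time and with arbitrarily small fixed failure probability, a union of tariffs $M$, a vector $y$, and a number $Z$ such that*

$$
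Z\ge\mathrm{OP}-O(\sigma),\qquad \mathcal J(M,y)\ge Z-O(\sigma)\ \text{ under every tie-breaking rule}.
$$

**Other Notation and Parameters.** Products, minima $\wedge$ and positive parts of vectors are coordinatewise. "Lipschitz" refers to $\|\cdot\|$ unless stated otherwise, and $O(\cdot)$ hides absolute constants only.

Fix $\sigma\le1/2$ with $1/\sigma$ an integer. Put $\kappa=\sigma^2$ and $W=8\kappa^{1-1/\kappa}$. The other constants are chosen as follows; Section 5 lists the exact requirements.

- Given $\tau$ and $C$, we take $\zeta$ sufficiently small and then $C'=C'(\tau,C)$ sufficiently large.
- The number $C$ is one of the first $\lceil 2W/(\kappa\tau^2)\rceil$ terms of the sequence that starts at $1$ and iterates $C\mapsto C'$.
- The number $\tau'=\tau'(\tau)\le\tau/2$ is the reciprocal of an integer, sufficiently small for all these candidates for $C$.
- The number $\tau$ is one of the first $1/\kappa$ terms of the sequence that starts at $1$ and iterates $\tau\mapsto\tau'$.

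Each constant therefore ranges over a finite set determined by $\sigma$.

## 3 Landscape Analysis and Penalty Method

Assumption 2 is in force in Sections 3–5. Proofs for this section are in Appendix B.

### 3.1 The Penalized Objective

Let $M^\sigma$ be $M$ with prices multiplied by $1-\sigma$. An entry is *$\alpha$-optimal* if its utility is within $\alpha$ of the best in its menu.

**Lemma 3.1.** *The following hold even if prices may be negative.*

*(a) If $(x,p)$ is $\alpha$-optimal for $v$ in $M$, then $\psi_\sigma(M,v)\ge p-\alpha/\sigma$.*

*(b) Every $\alpha$-optimal entry for $v$ in $M^\sigma$ has price at least $(1-\sigma)\psi_\sigma(M,v)-\alpha/\sigma$.*

*(c) The function $\psi_\sigma(M,\cdot)$ is $(2/\sigma)$-Lipschitz.*

Consequently, errors of order $\kappa$ in values or incentives cost $O(\sigma)$ in revenue.

### 3.2 A Coarse Model of the Buyer

We first separate high values from low values. Let $\Gamma=\{0,\tau,2\tau,\dots,1\}$.

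**Lemma 3.2.** *One can find $\tau$ and couple $v$ with vectors $h\in\Gamma^n$ and $\ell\in[0,\tau']^n$, whose $2n$ coordinates are independent, so that $h,\ell\le v$ and $\mathbb E\|v-h-\ell\|\le4\kappa$.*

Many items may have high values at once. The next lemma shows that most of them are interchangeable, in the sense that a small uniform quota $\eta$ already supplies their value.

**Lemma 3.3.** *One can compute $\eta\in(0,\kappa]$ and sets $F_a\subseteq[n]$ for $a\in[0,1)$, constant on the intervals $[j\tau,(j+1)\tau)$, with $\int_0^1\mathrm{rk}(F_a)\,da\le2$ and the following properties. Define*

$$
s_i(t)=\int_0^t1[i\notin F_a]\,da,\qquad T(x)=\int_0^1[\rho(x+1_{F_a})-|x|_1]\,da,
$$

$$
d(z)=\int_0^1[\mathrm{rk}(F_a)-\rho(\eta1_{F_a\cap\{z>a\}})]\,da .
$$

*Then $T$ is concave with values in $[0,2]$ on $P$, and $s(h)=(s_i(h_i))_i$ satisfies*

$$
\mathbb E|s(h)|_1\le W,\qquad \eta\,\mathbb E|s(h)|_1\le8\kappa,\qquad \mathbb E\,d(h)\le6\kappa.\tag{3}
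$$

*For $x\in P$, $Q\ge0$ and $z\in\Gamma^n$,*

$$
\Lambda(x,Q;z)\le T(x)+\langle Q,s(z)\rangle,\qquad \Lambda(x,Q;z)\ge T(x)-d(z)\ \text{ if }Q\ge\eta\mathbf1.\tag{4}
$$

*There are analogous functions $s',d'$ for $\ell$, satisfying (3) with the same $\eta$, such that for all $Q,Y\ge0$,*

$$
\Lambda(0,Q;\ell)\le\Lambda(0,Y+\eta\mathbf1;\ell)+\langle(Q-Y)_+,s'(\ell)\rangle+d'(\ell).\tag{5}
$$

Put $w_i=\mathbb E\,s_i'(\ell_i)$ and $L(Y)=\mathbb E\,\Lambda(0,Y+\eta\mathbf1;\ell)$. The function $L$ is concave with values in $[0,1]$. By (3) and (5),

$$
|L(Y)-L(Y')|\le\sum_i w_i|Y_i-Y_i'|+O(\kappa).\tag{6}
$$

We now reduce the high values that matter to boundedly many items.

**Lemma 3.4.** *One can compute $C$ and a family $\mathcal B$ of at most $K=K(\sigma,\tau,C)$ disjoint sets of items, called blocks, with baselines $b_B\in\Gamma$. One can also compute the laws of mutually independent variables*

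$$
\omega_i\in\Gamma\ \ (i\in[n]),\qquad I_B\in B,\qquad g_B\in\Gamma\cap[b_B,1]\ \ (B\in\mathcal B),
$$

*independent of $\ell$, with the properties below. Write $\pi_i=\Pr[I_B=i]>0$ for $i\in B$. Let $\hat h=\omega[I\leftarrow g]$ denote $\omega$ with each coordinate $I_B$ overwritten by $g_B$.*

*(a) We have $s(\omega)=0$ and $\mathbb E\|\omega\|\le1$. For $i\in B$ we have $\omega_i\le b_B$, $s_i(b_B)=0$ and $w_i\le W\pi_i/\kappa$.*

*(b) For every 1-Lipschitz $f$ and $J\subseteq\mathcal B$,*

$$
\mathbb E_I\big|\mathbb E_\omega f(\omega[I_J\leftarrow b_J])-\mathbb E_\omega f(\omega)\big|\le\zeta.
$$

*(c) For every 1-Lipschitz $f$, we have $|\mathbb Ef(v)-\mathbb Ef(\hat h+\ell)|=O(\kappa)$. Moreover, $\mathbb E[d(\hat h)+\eta|s(\hat h)|_1]=O(\kappa)$.*

We call $(I,g)$ the *coarse type*. There are at most $(n|\Gamma|)^K$ coarse types.

### 3.3 Quotas from Finite Differences

Separate directional derivatives need not give valid quotas.

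**Example 1.** Suppose a menu lets an additive buyer take any one item for free. At $v=0$, her utility has right derivative one in every coordinate. Yet the quota $\mathbf 1$ would give a buyer with two valuable items much more than the menu does.

A small perturbation removes this obstruction. Let $\chi=(\zeta/3)^{2K}$ and $\varrho_0=\zeta\chi^{2K/\zeta+1}$.

**Proposition 3.5.** *Let $u$ be the buyer's utility function for a finite menu whose allocations are at most $y$. Put $V(z)=\mathbb E_\ell\,u(z+\ell)$ for $z\in\mathbb R^n$. For every $z^0\in\mathbb R^n$ and $I\in\prod_B B$, there are $z$ with $|z-z^0|_1\le\zeta$ and $Y\in[0,y]$ with the following properties. Let $x(\ell)$ be a best-response allocation at $z+\ell$, and let $X_B=\mathbb E\,x_{I_B}(\ell)$.*

*(a) For every $i$, we have $\mathbb E[(x_i(\ell)-Y_i)_+\mid\ell_i]\le4\sqrt{\tau'}/\varrho_0$.*

*(b) For each $I''\in\prod_B B$ there is $G=G(I'')\in[0,Y]$ with $|G_{I_B}-X_B|\le2\zeta$ for all $B$ and*

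$$
V(z')\ge V(z^0)+\langle G,z'-z^0\rangle-2\zeta\qquad\text{for all }z'.
$$

*If the $I''_B$ are drawn independently according to $\pi$, then $\mathbb E\sum_B(Y-G)_{I''_B}\le2K\zeta$.*

## 4 Algorithm

### 4.1 A Linear Program over Coarse Types

Let $\hat L$ be the empirical version of $L$ from $\mathrm{poly}(n/\kappa)$ samples of $\ell$. Each sampled function has values in $[0,n]$ and is $n$-Lipschitz in the maximum norm. Hoeffding's inequality on a grid of mesh $\kappa/(4n)$ gives $\sup_{[0,1]^n}|\hat L-L|\le\kappa$ with any fixed confidence. We condition on this event.

The program has a variable $y\in[0,1]^n$. For each coarse type it has a utility $U\ge0$, a quota $Y\in[0,y]$, and amounts $X_B\ge0$. We require $x:=\sum_BX_Be_{I_B}$ to satisfy $x\in P$ and $x\le y$.

For $J\subseteq\mathcal B$, obtain $I'$ from $I$ by independently resampling the blocks in $J$, and let $g'$ be an independent copy of $g$. The modeled gain of type $(I',g')$ from reporting $(I,g)$ is

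$$
\Delta_J=U(I,g)-U(I',g')+\sum_{B\notin J}X_B(g'_B-g_B)+\sum_{B\in J}\big[X_B(b_B-g_B)+Y_{I'_B}(g'_B-b_B)\big],
$$

where $X,Y$ belong to $(I,g)$. We solve

$$
\begin{aligned}
Z:=\max\quad&\mathbb E\big[\langle X,g\rangle+T(x)+\hat L(Y)-U\big]+\sum_ir_i(1-y_i)\\
\text{s.t.}\quad&\mathbb E(\Delta_J)_+\le7K\zeta\qquad(J\subseteq\mathcal B).
\end{aligned}\tag{LP}
$$

By (1) and (2), the concave terms can be represented by auxiliary points of $P$. Thus (LP) is a linear program with polynomially many variables and a polynomial-time separation oracle.

### 4.2 Rounding to a Menu

A buyer offered many different quota vectors could pick one that happens to suit her low values. We prevent this by averaging.

Partition each block into *classes*. The *cell* $c$ of $I$ is the tuple of classes of the $I_B$. Let $\bar U,\bar X,\bar Y$ be the conditional means of the solution given $(c,g)$. Obtain $\hat Y$ from $\bar Y$ by taking $\pi$-weighted averages of coordinates within each class, leaving items outside the blocks unchanged.

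The *pattern* of $I$ is the list of ranks $\mathrm{rk}(I_J\cup F)$, where $J\subseteq\mathcal B$ and $F$ is empty or one of the $F_a$. Call $I$ *typical* if it has the most probable pattern in its cell, with one such pattern fixed per cell. Set $\gamma=(\kappa^2/(WK))^2$.

**Lemma 4.1.** *One can compute a partition into at most $N=N(\sigma,\tau,K)$ classes such that:*

*(a) $y$ varies by at most $\kappa$ within each class;*

*(b) $I$ is typical with probability at least $1-\gamma$;*

*(c) $\mathbb E\sum_B\sum_{i\in B}\pi_i|\bar Y_i-\hat Y_i|\le\gamma$.*

Put $p_0=\gamma/(N|\Gamma|)^K$. *Keep* a pair $(c,g)$ if it has probability at least $p_0$ and $I$ is atypical within $c$ with conditional probability at most $\sqrt\gamma$. Keep a coarse type if its pair is kept and $I$ is typical.

**Algorithm 1 (Quota Relaxation and Rounding).**

1. Construct the model of Section 3.2, solve (LP), and compute the partition of Lemma 4.1.
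2. For each kept pair, let $\tilde X$ be the mean of $X$ given $(c,g)$ and that $I$ is typical.
3. Start with the entry $(0,0)$. For each kept type $(I,g)$, add the tariff
$$
x=\sum_B\tilde X_Be_{I_B},\qquad Q=Y^\circ+\eta\mathbf1,\qquad p=\langle\tilde X,g\rangle+T(x)+\hat L(\hat Y)-\bar U,
$$
where $Y^\circ$ is $\hat Y$ with the coordinates $I_B$ set to zero.
4. If some tariff has negative price, raise all tariff prices equally until the least is zero. Call the resulting menu $M_0$.
5. Return $M_0^\sigma$, the vector $y^+=(y+2\kappa\mathbf1)\wedge\mathbf1$, and $Z$.

## 5 Analysis

We require

$$
\zeta\le\frac{\kappa p_0^2}{7K},\qquad
C'\ge\max\Big\{2C,\frac{4K^2}{\beta\zeta^2}\Big\},\qquad
\sqrt{\tau'}\le\kappa\min\Big\{\frac{\varrho_0}{W},\,p_0,\,\frac{\tau}{K}\Big\},\tag{7}
$$

where $\beta$ is defined in Appendix B.4. The quantities $\beta,K,N,p_0$ depend only on $(\sigma,\tau,C)$, so (7) respects the order of choices in Section 2.

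**Theorem 5.1 (Relaxation).** $Z\ge\mathrm{OP}-O(\sigma)$.

**Theorem 5.2 (Rounding).** *The allocations of $M_0^\sigma$ lie in $P$ and are at most $y^+$. Under every tie-breaking rule, $\mathcal J(M_0^\sigma,y^+)\ge Z-O(\sigma)$.*

The proofs are in Appendix C. For fixed $\sigma$, every step of Algorithm 1 takes polynomial time, and expectations over coarse types are computed by enumeration. Proposition 2.1 now gives Theorem 1.1. Theorem 1.2 is proved in Appendix E.

## 6 Conclusion

Revenue maximization for a matroid buyer admits a polynomial-time approximation scheme, although near-optimal menus can require exponentially many entries. Three questions are not addressed here.

**Dependence on the Accuracy.** The exponent in the running time comes from iterated regularity arguments and is enormous. Can the time for general matroids be reduced to $f(\epsilon)\cdot\mathrm{poly}(n)$?

**Beyond Matroids.** The proof uses diminishing returns and the greedy formula (2). It does not give a polynomial-time scheme for general downward-closed constraints or subadditive valuations.

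**Several Buyers.** With several matroid buyers, quotas would have to constrain interim allocations, which our rounding does not control.

## References

- [BGN17] M. Babaioff, Y. Gonczarowski, N. Nisan. The menu-size complexity of revenue approximation. STOC 2017.
- [BILW20] M. Babaioff, N. Immorlica, B. Lucier, S. M. Weinberg. A simple and approximately optimal mechanism for an additive buyer. JACM, 2020.
- [CDO+15] X. Chen, I. Diakonikolas, A. Orfanou, D. Paparas, X. Sun, M. Yannakakis. On the complexity of optimal lottery pricing and randomized mechanisms. FOCS 2015.
- [CHK07] S. Chawla, J. Hartline, R. Kleinberg. Algorithmic pricing via virtual valuations. EC 2007.
- [CM16] S. Chawla, J. B. Miller. Mechanism design for subadditive agents via an ex ante relaxation. EC 2016.
- [COZ22] Y. Cai, A. Oikonomou, M. Zhao. Computing simple mechanisms: Lift-and-round over marginal reduced forms. STOC 2022.
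- [CZ17] Y. Cai, M. Zhao. Simple mechanisms for subadditive buyers via duality. STOC 2017.
- [DDT14] C. Daskalakis, A. Deckelbaum, C. Tzamos. The complexity of optimal mechanism design. SODA 2014.
- [DW12] C. Daskalakis, S. M. Weinberg. Symmetries and optimal multi-dimensional mechanism design. EC 2012.
- [Edm70] J. Edmonds. Submodular functions, matroids, and certain polyhedra. In *Combinatorial Structures and Their Applications*, 1970.
- [FK99] A. Frieze, R. Kannan. Quick approximation to matrices and applications. Combinatorica, 1999.
- [FPS19] J. Fox, J. Pach, A. Suk. Erdős–Hajnal conjecture for graphs with bounded VC-dimension. Discrete Comput. Geom., 2019.
- [GLS88] M. Grötschel, L. Lovász, A. Schrijver. *Geometric Algorithms and Combinatorial Optimization*. Springer, 1988.
- [Hua26] Y. Huang. A Bulow-Klemperer theorem for bundling and improved approximation bounds for simple auctions. arXiv:2610.24973.
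- [JL26] Y. Jin, P. Lu. Benchmark-tight approximation ratio of simple mechanism for a unit-demand buyer. arXiv:2606.10169.
- [KKT95] D. Karger, P. Klein, R. Tarjan. A randomized linear-time algorithm to find minimum spanning trees. JACM, 1995.
- [KKWN24] J. Kwon, D. Kwon, S. Wright, R. Nowak. On penalty methods for nonconvex bilevel optimization and first-order stochastic approximation. ICLR 2024; arXiv:2309.01753.
- [KMS+19] P. Kothari, D. Mohan, A. Schvartzman, S. Singla, S. M. Weinberg. Approximation schemes for a unit-demand buyer with independent items via symmetries. FOCS 2019.
- [LS10] L. Lovász, B. Szegedy. Regularity partitions and the topology of graphons. In *An Irregular Mind*, 2010.
- [Rub16] A. Rubinstein. On the computational complexity of optimal simple mechanisms. ITCS 2016.
- [RW15] A. Rubinstein, S. M. Weinberg. Simple mechanisms for a subadditive buyer and applications to revenue monotonicity. EC 2015.
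- [RZ21] A. Rubinstein, J. Zhao. The randomized communication complexity of randomized auctions. STOC 2021.

## Appendix A Auxiliary Lemmas

**Lemma A.1.** *Let $R$ contain each $i$ independently with probability $q_i$. Then $\mathbb E\,\mathrm{rk}(R)\le\rho(q)$, and $\rho(\alpha q)\le(1+\alpha)\mathbb E\,\mathrm{rk}(R)$ for $\alpha\ge0$.*

*Proof.* The first claim is Jensen's inequality. For the second, take $S=\mathrm{span}(R)$ in (1) and average. The sum $\sum_iq_i\Pr[i\notin\mathrm{span}(R)]$ is at most $\sum_iq_i\Pr[i\notin\mathrm{span}(R\setminus\{i\})]$. This is the expected number of coloops of $R$, which is at most $\mathbb E\,\mathrm{rk}(R)$. ∎

**Lemma A.2.** *Let $f$ be a maximum of affine functions with slopes in $P$. If $\xi$ has independent coordinates in $[0,t]$, then $\mathrm{Var}f(\xi)\le t\,\mathbb E\|\xi\|$.*

*Proof.* Let $x$ be a maximizing slope at $\xi$. Setting $\xi_i$ to zero decreases $f$ by an amount in $[0,x_i\xi_i]$. The Efron–Stein inequality gives $\mathrm{Var}f\le\mathbb E\sum_i(x_i\xi_i)^2\le t\,\mathbb E\|\xi\|$. ∎

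**Lemma A.3.** *For $x\in P$, $Q\ge0$, $z\in\Gamma^n$ and $\ell\in[0,\tau']^n$,*

$$
0\le\Lambda(x,Q;z)+\Lambda(0,Q;\ell)-\Lambda(x,Q;z+\ell)\le\tau'\big(|x|_1+\|z\|/\tau\big).
$$

*Proof.* The first inequality holds because $P$ is downward closed. Let $x'$ attain $\Lambda(x,Q;z)$ and be supported where $z>0$, so that $|x'|_1\le\|z\|/\tau$. Then

$$
\Lambda(x,Q;z+\ell)\ge\Lambda(x,Q;z)+\Lambda(x+x',Q-x';\ell).
$$

By (2), the last term is at least $\int_0^{\tau'}[\rho(Q1_{\{\ell>a\}})-|x+x'|_1]\,da=\Lambda(0,Q;\ell)-\tau'|x+x'|_1$. ∎

## Appendix B Deferred Proofs in Section 3

### B.1 Proof of Lemma 3.1

In (a), evaluating the given entry yields $l_M(v,\sigma)\ge l_M(v,0)-\alpha+\sigma p$. In (b), if the entry has undiscounted price $p$, then $l_M(v,\sigma)-\alpha\le l_M(v,0)+\sigma p$. For (c), both value functions are 1-Lipschitz. ∎

### B.2 Proof of Lemma 3.2

Let $q_i^a=\Pr[v_i>a]$. Lemma A.1 gives $\int\rho(q^a)\,da\le2\mathbb E\|v\|\le2$. The $1/\kappa$ candidate intervals $(\tau',\tau)$ are disjoint, so we can find one with $\int_{\tau'}^\tau\rho(q^a)\,da\le2\kappa$.

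Set $h_i=\tau\lfloor v_i/\tau\rfloor$. If $v_i<\tau$, set $\ell_i=v_i\wedge\tau'$. Otherwise draw $\ell_i$ afresh from the law of $v_i\wedge\tau'$ given $v_i<\tau$, taking zero if this event is null. Independence and $h,\ell\le v$ follow.

Coordinatewise, $|v-h-\ell|\le2(v\wedge\tau-\tau')_+$. The expected norm of the right side is $2\int_{\tau'}^\tau\mathbb E\,\mathrm{rk}\{v>a\}\,da\le4\kappa$. ∎

### B.3 Proof of Lemma 3.3

For $\xi\in\{h,\ell\}$, put $q_i^a=\Pr[\xi_i>a]$ and $\Phi_\xi(t)=\int\rho(tq^a)\,da$. Each $\Phi_\xi$ is nondecreasing, and $\Phi_\xi(1)\le2$ by Lemma A.1. Hence some $\eta\in\{\kappa,\kappa^2,\dots,\kappa^{1/\kappa}\}$ satisfies $\Phi_\xi(\eta)-\Phi_\xi(\kappa\eta)\le4\kappa$ for both choices of $\xi$.

We treat $\xi=h$; the construction for $\ell$ is identical. Let $F_a$ minimize (1) at $\eta q^a$. Put $A=\int\mathrm{rk}(F_a)\,da$ and $S=\mathbb E|s(h)|_1$. Then

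$$
\Phi_h(\eta)=A+\eta S,\qquad \Phi_h(\kappa\eta)\le A+\kappa\eta S.
$$

Thus $A\le2$, $\eta S\le8\kappa$ and $S\le W$.

Subsample $\{h>a\}$ at rate $\eta$. The two parts of Lemma A.1 give $\mathbb E\rho(\eta1_{\{h>a\}})\ge(1-\kappa)\rho(\kappa\eta q^a)$. Removing the items outside $F_a$ costs at most $\eta S$ after integration. Therefore

$$
\mathbb E\,d(h)\le A+\eta S-(1-\kappa)\Phi_h(\kappa\eta)\le6\kappa.
$$

This proves (3). The properties of $T$ follow from concavity and diminishing returns of $\rho$.

For any sets $D,F$ and vectors $Z,Q\ge0$, we have

$$
\rho(Z+Q1_D)\le\rho(Z+1_F)+\sum_{i\in D\setminus F}Q_i,
$$

$$
\rho(Z+1_F)\le\rho(Z+\eta1_D)+\mathrm{rk}(F)-\rho(\eta1_{D\cap F}).
$$

The first follows from truncation and the Lipschitz bound. The second follows from diminishing returns and monotonicity.

Integrating them with $Z=x$, $D=\{z>a\}$ and $F=F_a$ gives (4). For (5), use the sets constructed for $\ell$, take $D=\{\ell>a\}$ and $Z=Y1_D$, and replace $Q$ by $(Q-Y)_+$. Chain the two inequalities and integrate. ∎

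### B.4 Proof of Lemma 3.4

**Discarding items.** Let $\theta_i=\Pr[s_i(h_i)>0]$. A positive $s_i(h_i)$ is at least $\tau$, so $\sum_i\theta_i\le\Theta:=W/\tau$.

Each item with $\theta_i>0$ has at most $2/\tau$ ratios $\Pr[h_i\ge a]/\theta_i$, $a\in\Gamma$. The candidate intervals $(C,C']$ are disjoint. Choose one such that the items with a ratio in it have total $\theta$-mass at most $\kappa$.

Discard these items, those with $\theta_i=0$, and those with $w_i>W\theta_i/\kappa$. The last group has mass at most $\kappa$, because $\sum_iw_i\le W$. A discarded item belongs to no block. Its variable $\omega_i$ has the law of $h_i1[s_i(h_i)=0]$, a change of expected size at most $\theta_i$.

**Heavy items.** A remaining item with $\theta_i\ge1/C$ forms its own block. Set $b_B=\omega_i=0$ and give $g_B$ the law of $h_i$.

**Light items.** Every other item has $\theta_i<1/C'$, as its ratio at $a=0$ shows. Let $b_i$ be the largest $a\in\Gamma$ with $\Pr[h_i\ge a]>C'\theta_i$. Then $\Pr[h_i>b_i]\le C\theta_i$. Also $s_i(b_i)=0$, since otherwise $\Pr[h_i\ge b_i]\le\theta_i$. Give $\omega_i$ the law of $h_i$ conditional on $h_i\le b_i$. Since $C'\ge2C$,

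$$
\Pr[\omega_i=b_i]\ge C'\theta_i/2.\tag{8}
$$

Moreover, $h_i$ has the law of the maximum of $\omega_i$ and an independent *mark* distributed as $h_i1[h_i>b_i]$.

Group light items by $b_i$ and by a rounding of the profile $(\Pr[h_i=a]/\theta_i)_{a>b_i}$, so that profiles in one group are within $\kappa/\Theta$ in $\ell_1$. Profile coordinates lie in $[0,C]$, so there are at most $N_0=N_0(\sigma,\tau,C)$ groups.

Put $\beta=\kappa/(C^2\Theta N_0)$. By (7), each light item has $\theta_i\le\beta$. Pack each group into blocks with mass $\theta_B\in[\beta,2\beta]$ and discard the remainder, whose mass is less than $\beta$. The total discarded mass is now at most $3\kappa$. There are at most $K:=\lceil\Theta/\beta\rceil$ blocks, including the heavy ones.

For a light block, let $b_B$ be the common value of $b_i$ and put $\pi_i=\theta_i/\theta_B$. Set $\Pr[g_B=a]=\sum_{i\in B}\Pr[h_i=a]$ for $a>b_B$, and put the remaining probability on $b_B$. Part (a) follows, since $\theta_B\le1$ and $\omega$ is stochastically dominated by $h$.

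**Part (b).** Lemma A.2 gives $\mathbb E\|\omega\|^2\le2$. Thus every 1-Lipschitz $f$ has $\mathrm{Var}f(\omega)\le2$. The functions $f_i(\omega_i)=\mathbb E[f\mid\omega_i]-\mathbb Ef$ are orthogonal projections of $f-\mathbb Ef$ onto mutually orthogonal subspaces, so $\sum_i\mathbb Ef_i^2\le2$. For a light block, (8) yields

$$
\sum_{i\in B}\pi_if_i(b_B)^2\le\frac4{C'\beta}.
$$

Overwriting $\omega_{I_B}$ by $b_B$ therefore changes $\mathbb E_\omega f$ by at most $2/\sqrt{C'\beta}$ in mean absolute value. For a heavy block it changes nothing. Overwrite the blocks one at a time. Each intermediate function is 1-Lipschitz, so (7) proves (b).

**Part (c).** In a light block, the expected number of nonzero marks is $m_B\le C\theta_B$. Compare these marks with a single mark of value $g_B$ at $I_B$, present only when $g_B>b_B$. Its expected number is also $m_B$.

The original marks consist exactly of value $a$ at $i$ with probability at least $(1-m_B)\Pr[h_i=a]$. Closeness of profiles gives

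$$
\sum_{i\in B,\ a>b_B}\big|\Pr[h_i=a]-\pi_i\Pr[g_B=a]\big|\le\theta_B\kappa/\Theta.
$$

We can therefore couple the two so that they agree on a single mark with probability at least $m_B-m_B^2-\theta_B\kappa/\Theta$. Their expected $\ell_1$ distance is then at most $2(m_B^2+\theta_B\kappa/\Theta)$, which sums to $O(\kappa)$ over the blocks.

Let $\tilde h$ be $\omega$ overwritten only in the blocks with $g_B>b_B$. We have coupled it to $h$ with $\mathbb E|h-\tilde h|_1=O(\kappa)$. Passing from $\tilde h$ to $\hat h$ overwrites by baselines in the remaining blocks. Apply (b) conditionally on $g$, $\ell$ and the other $I_B$. Together with Lemma 3.2, this proves the first claim.

Finally, $d$ and $|s(\cdot)|_1$ are 1-Lipschitz in $\ell_1$, while $d(\hat h)\le d(\tilde h)$ and $s(\hat h)=s(\tilde h)$. The second claim follows from (3). ∎

### B.5 Proof of Proposition 3.5

The function $V$ is convex, and its subgradients lie in $[0,y]$. All balls below are closed $\ell_1$ balls. For a ball $\mathbb B$, define

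$$
Y_i(\mathbb B)=\max\{G_i:G\in\partial V(z),\ z\in\mathbb B\},\qquad
\phi(\mathbb B)=\sum_B\Big(Y_{I_B}(\mathbb B)+\sum_{i\in B}\pi_iY_i(\mathbb B)\Big).
$$

Both are monotone under inclusion, and $0\le\phi\le2K$.

**A stable ball.** Start with $\mathbb B(z^0,\zeta)$. Whenever a sub-ball of relative radius at least $\chi$ decreases $\phi$ by more than $\zeta$, move to it. After at most $2K/\zeta$ moves we reach a ball $\mathbb B^*$ with no such sub-ball. Set $Y=Y(\mathbb B^*)$.

**Pinning a coordinate.** Given $\mathbb B(z,\varrho)$ and $j$, let $z^1$ and $G^1\in\partial V(z^1)$ attain $Y_j(\mathbb B(z,\varrho/3))$. To *pin* $j$, pass to

$$
\mathbb B\big(z^1+\tfrac\varrho3e_j,\ \tfrac{\zeta\varrho}3\big)\subseteq\mathbb B(z,\varrho).
$$

For any subgradient $G$ on the new ball, monotonicity of $\partial V$ gives $\langle G-G^1,\frac\varrho3e_j+\xi\rangle\ge0$ for some $\xi$ with $|\xi|_1\le\zeta\varrho/3$. Hence

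$$
G_j\ge Y_j(\mathbb B(z,\varrho/3))-\zeta.\tag{9}
$$

Starting from $\mathbb B^*$, pin all the $I_B$. Let $z$ and $\varrho\ge\varrho_0$ be the resulting center and radius. Then pin the $I''_B$ one at a time, and let $G$ be a subgradient at the final center.

Every inner ball used in (9) has radius at least $\chi$ times that of $\mathbb B^*$. Stability therefore shows that all subgradients on $\mathbb B(z,\varrho)$ have coordinate $I_B$ in $[Y_{I_B}-2\zeta,Y_{I_B}]$. This applies to $G$ and to $\mathbb E\,x(\ell)\in\partial V(z)$.

When $I''_B$ is pinned, it is independent of the current ball. Stability and (9) thus give $\mathbb E(Y-G)_{I''_B}\le2\zeta$. The final center is within $\zeta$ of $z^0$, so its subgradient inequality completes (b).

**The finite difference.** Optimality of $x(\ell)$ gives

$$
x_i(\ell)\le\frac{u(z+\varrho e_i+\ell)-u(z+\ell)}{\varrho}.
$$

The mean of the right side is $(V(z+\varrho e_i)-V(z))/\varrho\le Y_i$. By Lemma A.2, each term in the numerator has mean absolute deviation at most $\sqrt{\tau'}$. Replacing $\ell_i$ by any fixed value in $[0,\tau']$ changes each term by at most $\tau'$. Hence $\mathbb E[(x_i-Y_i)_+\mid\ell_i]\le2(\sqrt{\tau'}+\tau')/\varrho$, proving (a). ∎

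## Appendix C Analysis for Algorithm 1

### C.1 Proof of Theorem 5.1

Let a finite menu $M$ and a vector $y$ attain $\mathrm{OP}$. Let $u=l_M(\cdot,\sigma)$ be the utility function of $M^\sigma$. For each $(I,g,\omega)$, apply Proposition 3.5 at $z^0=\omega[I\leftarrow g]$ to obtain $z$, $X^\omega$ and $Y^\omega$. Define

$$
U(I,g)=\mathbb E_\omega V(z^0),\qquad X(I,g)=\mathbb E_\omega X^\omega,\qquad Y(I,g)=\mathbb E_\omega Y^\omega.
$$

The nonnegativity, polytope and cap constraints hold by construction.

**Incentive constraints.** Fix $J$. Draw $I''$ independently, and let $I'$ agree with $I''$ on $J$ and with $I$ elsewhere. Put $z'=\omega[I_J\leftarrow b_J][I'\leftarrow g']$. Since $G\ge0$ and $\omega_i\le b_B$ on $B$,

$$
\langle G,z'-z^0\rangle\ge\sum_{B\notin J}G_{I_B}(g'_B-g_B)+\sum_{B\in J}\big[G_{I_B}(b_B-g_B)+G_{I'_B}(g'_B-b_B)\big].
$$

This also holds when resampling happens to give $I'_B=I_B$. Apply Proposition 3.5(b) and average over $\omega$:

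$$
\Delta_J\le2\zeta+2K\zeta+\mathbb E_\omega\sum_B(Y^\omega-G)_{I''_B}+\big|\mathbb E_\omega V(z')-U(I',g')\big|.
$$

All terms on the right are nonnegative, and the third has mean at most $2K\zeta$. Given $(I',g')$, the coordinates $I_J$ still have their original law. Lemma 3.4(b), applied to $\omega\mapsto V(\omega[I'\leftarrow g'])$, bounds the mean of the last term by $\zeta$. Thus $\mathbb E(\Delta_J)_+\le7K\zeta$.

**Objective.** Let $(x(\ell),p(\ell))$ be the chosen entry of $M^\sigma$ at $z+\ell$. It is $2\zeta$-optimal at $z^0+\ell$. By Lemma 3.1(b),

$$
(1-\sigma)\psi_\sigma(M,z^0+\ell)-2\zeta/\sigma\le p(\ell)\le\langle x(\ell),z^0+\ell\rangle-u(z^0+\ell)+2\zeta.\tag{10}
$$

Let $x_I$ be $x(\ell)$ with all coordinates outside $I$ set to zero. Since $s(z^0)$ vanishes outside $I$, inequality (4) with $Q=x(\ell)-x_I$ gives

$$
\langle x(\ell),z^0\rangle\le\sum_Bx_{I_B}(\ell)g_B+T(x_I).
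$$

Inequality (5) with $Q=x(\ell)$, followed by Proposition 3.5(a) and (7), gives

$$
\mathbb E_\ell\langle x(\ell),\ell\rangle\le L(Y^\omega)+4W\sqrt{\tau'}/\varrho_0+6\kappa\le L(Y^\omega)+10\kappa.
$$

Average (10) and use the concavity of $T$ and $L$. We obtain

$$
\mathbb E[\langle X,g\rangle+T(x)+\hat L(Y)-U]\ge(1-\sigma)\mathbb E\psi_\sigma(M,\hat h+\ell)-O(\sigma).
$$

By Lemmas 3.4(c) and 3.1(a,c), together with $\mathbb E\,p_M(v)\le1$, the right side is at least $\mathbb E\,p_M(v)-O(\sigma)$. Adding $\sum_ir_i(1-y_i)$ completes the proof. ∎

### C.2 Proof of Lemma 4.1

For $i,j\in B$, let $D(i,j)$ be the probability, over the other coordinates of $I$, that $I_B=i$ and $I_B=j$ give different patterns. This is a pseudometric. Patterns differ only if some flat $\mathrm{span}(I_J\cup F)$ with $B\notin J$ contains exactly one of $i,j$. These flats have rank at most $k=K+2/\tau$.

Suppose $n_0$ items have pairwise distances greater than $\gamma_1:=\gamma/(2K)$. A union bound shows that some $m=\lceil2\ln n_0/\gamma_1\rceil+1$ samples of $I$ distinguish every pair. They supply at most $m_1=m2^K(1+1/\tau)$ flats.

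An item's membership list is determined by the intersection of the listed flats containing it. That intersection is generated by at most $k+1$ of them, because each proper intersection of flats lowers the rank. Consequently $n_0\le(m_1+1)^{k+1}$. Since $m_1$ is logarithmic in $n_0$, this bounds $n_0$ in terms of $\gamma,K,\tau$.

A maximal separated set now gives boundedly many classes of diameter at most $\gamma/K$. Refine them to obtain (a).

For any further refinement, resample the coordinates of $I$ one at a time within their classes. Each step preserves the law of $I$ and changes the pattern with probability at most $\gamma/K$. Two independent draws from a cell have different patterns with probability at least the cell's atypical fraction. This proves (b).

For (c), start from this partition and refine repeatedly. At stage $t$, let $\bar Y^{(t)}$ be the conditional mean of $Y$ given the current cell and $g$. Split each class according to all the numbers $\bar Y_i^{(t)}(c,g)$, rounded to multiples of $\gamma_1$.

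The sequence $\bar Y^{(t)}$ is a martingale. In the norm $\|A\|_*^2=\mathbb E\sum_B\sum_{i\in B}\pi_iA_i^2$, its squared norm is at most $K$. Within $\lceil\gamma_1^{-2}\rceil$ stages, we therefore have $\|\bar Y^{(t+1)}-\bar Y^{(t)}\|_*\le\sqrt K\gamma_1$.

Use partition $t+1$. The rounded $\bar Y^{(t)}$ is constant on its classes, and class averaging is an orthogonal projection. Hence $\|\bar Y-\hat Y\|_*\le2\sqrt K\gamma_1$, and Cauchy–Schwarz gives (c). Both the number of stages and the growth at each stage are bounded in terms of $\sigma,\tau,K$. ∎

### C.3 Proof of Theorem 5.2

**Feasibility.** A coarse type is kept with probability at least $1-3\sqrt\gamma$. For $x=\sum_BX_Be_{I_B}$, membership in $P$ means $\sum_{B\in J}X_B\le\mathrm{rk}(I_J)$ for all $J$. Also, (1) gives

$$
\rho(x+1_F)=\min_J\Big\{\mathrm{rk}(I_J\cup F)+\sum_{B\notin J}X_B\Big\}.
$$

Thus feasibility and $T(x)$ depend only on $X$ and the pattern. Convexity shows that the vector $x$ in Step 3 lies in $P$. Lemma 4.1(a) and $\eta\le\kappa$ give the cap $y^+$.

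**Prices.** Let $R(c,g)\le K+4$ be the conditional mean of the bracket in the objective of (LP). For a kept pair, $|\tilde X_B-\bar X_B|\le\sqrt\gamma$. Concavity of $T$ and $\hat L$, together with (6), shows that its price in Step 3 satisfies

$$
p\ge R(c,g)-O(\kappa)-\sum_iw_i|\bar Y_i-\hat Y_i|.
$$

By Lemmas 3.4(a) and 4.1(c), the last sum has mean at most $W\gamma/\kappa\le\kappa$. Therefore

$$
\mathbb E[p\,1_{\rm kept}]\ge Z-\sum_ir_i(1-y_i)-O(\kappa).\tag{11}
$$

**Averaged incentives.** Let $(c,g)$ and $(c',g')$ be kept pairs whose cells agree outside $J$. In the experiment defining $\Delta_J$, they occur together with probability at least $p_0^2$. By (7), the conditional mean of $\Delta_J$ is at most $\kappa$.

Under this conditioning, $I$ and $I'$ have their usual laws within their cells, and $I'_B$ is independent of $I$ for $B\in J$. Replacing $\bar X$ by $\tilde X$ costs at most $K\sqrt\gamma\le\kappa$. Hence, for every $I'$ in $c'$,

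$$
\bar U(c,g)+\sum_{B\notin J}\tilde X_B(g'_B-g_B)+\sum_{B\in J}\big[\tilde X_B(b_B-g_B)+\hat Y_{I'_B}(g'_B-b_B)\big]\le\bar U(c',g')+2\kappa.\tag{12}
$$

**Actual utilities.** Consider the buyer $\hat h+\ell$, where $\hat h=\omega[I'\leftarrow g']$. Define

$$
e=d(\hat h)+\eta|s(\hat h)|_1+\tau'\Big(3K+\frac{\|\hat h\|}{\tau}\Big)+\max_{\text{kept pairs}}\big|\Lambda(0,\hat Y+\eta\mathbf1;\ell)-\hat L(\hat Y)\big|.
$$

There are at most $1/p_0$ kept pairs. By Lemma A.2, the last term has mean at most $\kappa+\sqrt{\tau'}/p_0$. Lemma 3.4, the bound $\mathbb E\|\hat h\|\le1+K$, and (7) now give $\mathbb Ee=O(\kappa)$.

Take the Step 3 tariff of a kept type $(I,g)$. The buyer's best utility within it is $\langle x,\hat h+\ell\rangle+\Lambda(x,Q;\hat h+\ell)-p$. Both $\langle x,\ell\rangle$ and the effect on low value of replacing $\hat Y$ by $Y^\circ$ are at most $K\tau'$. Lemma A.3 and (4) thus place this utility in

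$$
\big[A-e,\ A+\langle Y^\circ,s(\hat h)\rangle+e\big],\qquad A:=\bar U(c,g)+\langle x,\hat h\rangle-\langle\tilde X,g\rangle.
$$

Suppose $(I',g')$ is kept. Her own tariff gives at least $\bar U(c',g')-e$.

For any tariff, put $J=\{B:I_B\ne I'_B\}$. For $B\in J$ we have $\hat h_{I_B}\le b_B$ and $s_{I'_B}(g'_B)\le g'_B-b_B$. For $B\notin J$ we have $\hat h_{I_B}=g'_B$ and $Y^\circ_{I'_B}=0$. Outside $I'$, the vector $s(\hat h)$ vanishes. By (12), the tariff gives at most $\bar U(c',g')+2\kappa+e$. The null entry obeys the same bound.

Her own tariff therefore contains a $(2\kappa+2e)$-optimal entry.

**The penalty step.** By Lemma 3.1(a), before Step 4 each kept type has $\psi_\sigma\ge p-(2\kappa+2e)/\sigma$, where $p$ is her own tariff's price.

If Step 4 raises prices, the cheapest tariff weakly dominates the null entry both before and after the change, in both value functions. Thus $\psi_\sigma$ rises by the amount of the price increase. Afterwards $\psi_\sigma\ge0$ for every type. Consequently,

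$$
\mathbb E\psi_\sigma(M_0,\hat h+\ell)\ge\mathbb E[p\,1_{\rm kept}]-O(\sigma).
$$

Lemmas 3.1(c) and 3.4(c) transfer this bound to $v$. Under every tie-breaking rule, Lemma 3.1(b) shows that $M_0^\sigma$ earns at least $(1-\sigma)\mathbb E\psi_\sigma(M_0,v)$. Its revenue is at most one, so the factor $1-\sigma$ costs $O(\sigma)$. Combining this with (11) and $\sum_ir_i(y_i^+-y_i)\le2\kappa$ proves the theorem. ∎

## Appendix D Proof of Proposition 2.1

Here only Assumption 1 is imposed.

**Normalization.** Put $q_i^a=\Pr[v_i>a]$ and $S(R)=\sum_i\max_{t\ge R}t\Pr[v_i\ge t]$. We claim that every $R>48\,\mathrm{Rev}$ satisfies

$$
S(R)\le R,\qquad\int_0^R\rho(q^a)\,da\le R.\tag{13}
$$

Offering any single item at price $R$ shows that $\Pr[\max_iv_i\ge R]\le1/2$. Offering single items at the prices defining $S(R)$ then earns at least $S(R)/2$. This proves the first inequality.

Let $\mu=\mathbb E\|v\wedge R\|$. If $\mu\ge R/2$, Lemma A.2 and the Paley–Zygmund inequality give $\Pr[\|v\|\ge R/4]\ge1/12$. Offering any independent set at price $R/4$ would earn at least $R/48$, a contradiction. Thus $\mu<R/2$, and Lemma A.1 gives the second inequality.

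Compute the least integer power of two satisfying (13), and rescale it to one. Then $\mathrm{Rev}\ge1/96$. For $A\ge1$,

$$
\sum_i\Pr[v_i\ge A]\le1/A,\qquad\mathbb E\|v\wedge A\|^2\le10A.\tag{14}
$$

For the second bound, use $\|v\wedge A\|\le\|v\wedge1\|+\sum_i(v_i\wedge A-1)_+$. The first term has second moment at most two. The sum has mean at most $\ln A$ and variance at most $2A$.

**Payments of large types.** Fix an optimal finite menu with utility $u$. Given $v_{-i}$, let $\varphi_i(t)$ be the right derivative of $u(t,v_{-i})$. It is nondecreasing and lies in $[0,1]$. Taking $i$ to be a largest-value item,

$$
p(v)\le\|v_{-i}\|+\int_{(0,v_i]}t\,d\varphi_i(t).\tag{15}
$$

On the event $\max_iv_i>A$, the first term contributes at most

$$
\frac{\mathbb E\|v\wedge A\|}{A}+\sum_j\mathbb E\Big[v_j1[v_j>A]\Pr\big(\max_{i\ne j}v_i\ge v_j\mid v_j\big)\Big]\le\frac5{\sqrt A}.
$$

The second contributes at most $\sum_i\mathbb E\int t\Pr[v_i\ge t,\ v_i>A]\,d\varphi_i(t)\le S(A)$. Taking $A=1$ shows that $\mathrm{Rev}\le7$.

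**Upper bound by a core problem.** Let $\delta$ be small, with $1/\delta$ an integer. For $H\in\{\delta^{-3k}:1\le k\le1/\delta\}$, put $H_j=H/\delta^j$. Define a core instance by

$$
v_i^{c}=v_i1[v_i\le H],\qquad r_i=\max_{t\ge H_3}t\Pr[v_i\ge t].
$$

Let $t_i$ attain this maximum, and let $\mathrm{OP}_H$ be the core optimum. After division by $H$, the instance satisfies Assumption 2.

For some $H$, the types with $\max_iv_i\in(H,H_3]$ contribute at most $7\delta$ to the optimum. For this $H$, let $M'$ consist of the optimal menu's entries of price at most $H_1$. Let $y_i$ be their largest $i$th coordinate.

Types with $\max_iv_i\le H$ and $\|v\|\le H_1$ can retain their entries. The other types with $\max_iv_i\le H$ contribute at most $\mathbb E\|v^c\|^2/H_1\le10\delta$.

For $A=H_3$, splitting the integral at $H_2$ bounds the second contribution in (15) by

$$
\sum_i\Big(H_2\Pr[v_i>H_3]+r_i\big(1-\mathbb E\varphi_i(H_2)\big)\Big).
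$$

Convexity gives

$$
H_2\varphi_i(H_2)\ge u(H_2,v_{-i})-u(0,v_{-i})\ge y_iH_2-H_1-\|v_{-i}\|.
$$

Since $\varphi_i\ge0$ and $\min(H_2,\|v_{-i}\|)\le\|v\wedge H_2\|$, (14) yields $\mathbb E\varphi_i(H_2)\ge y_i-O(\delta)$. Altogether,

$$
\mathrm{Rev}\le\mathcal J(M',y)+O(\delta)\le\max_H\mathrm{OP}_H+O(\delta).\tag{16}
$$

**Extending a core menu.** Take any candidate $H$ and any core pair $(M,y)$. For each $i$, add the entry $(e_i,(1-y_i)t_i-H_1)$ if its price exceeds $H_1$.

When $\max_iv_i\le H$, the added entries have negative utility. Restricting the core revenue to this event loses at most

$$
\sum_i\Pr[v_i>H]\,\mathbb E\|v^c_{-i}\|\le\sqrt{10/H}=O(\delta).
$$

On the event $\{v_i\ge t_i,\ \|v_{-i}\|<H_1\}$, entry $i$, if added, gives utility at least $y_iv_i+H_1$. It is then the unique best response. These events are disjoint from one another and from $\{\max_iv_i\le H\}$. By (14), they contribute at least

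$$
(1-10/H_1)\sum_i\big((1-y_i)t_i-2H_1\big)_+\Pr[v_i\ge t_i]\ge\sum_ir_i(1-y_i)-O(\delta).
$$

The extended menu therefore earns at least $\mathcal J(M,y)-O(\delta)$.

Run the core algorithm for every $H$, with $\sigma\le\delta^{1+3/\delta}$ and failure probability at most $\delta/3$. After undoing the division by $H$, each error is $O(\delta)$. Extend the menu with the largest returned value $Z$ in these units. By (16), it earns at least $\mathrm{Rev}-O(\delta)$. Since $\mathrm{Rev}\ge1/96$, taking $\delta$ to be a sufficiently small multiple of $\epsilon$ completes the proof. ∎

## Appendix E Proof of Theorem 1.2

Split $n=3m$ items into triples, and let the buyer use at most one item per triple. Put $H=n^4$. Independently, each value equals $H$ with probability $1/(4H)$ and is otherwise uniform on $\{0,1\}$. Call a type *ordinary* if no value equals $H$.

**A large menu.** Offer every $x\in P$ with $x\le\frac12\mathbf1$ at price $11m/16-m^{2/3}$. Also offer each single item at price $H/2-m$.

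Under the first offer, a triple containing $k$ ones is worth $\min(1,k/2)$ to an ordinary type. Its mean is $11/16$, so by Chebyshev's inequality an ordinary type buys with probability $1-o(1)$. A type with exactly one value $H$ strictly prefers the corresponding single item. Hence

$$
\mathrm{Rev}\ge\Big(\frac{11}{16}+\frac38-o(1)\Big)m=\Big(\frac{17}{16}-o(1)\Big)m.
$$

**Any small menu.** Consider a menu of at most $e^{m/40000}$ lotteries over arbitrary sets. Let $y_i$ be the largest probability of receiving $i$ among the entries of price at most $m$. Ordinary types buy only such entries.

A fixed set of $k$ items in a triple has expected ordinary value $1-2^{-k}\le(1+k)/4$, for $k=0,1,2,3$. Each such entry therefore has expected value at most $(m+\sum_iy_i)/4$.

Its value is a sum of $m$ independent variables in $[0,1]$. By Hoeffding's inequality and a union bound, the probability that any entry exceeds its mean by $m/200$ is at most $e^{m/40000-m/20000}=o(1)$. Ordinary types thus contribute at most

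$$
\frac{m+\sum_iy_i}{4}+\frac m{200}+o(m).
$$

A type whose only value $H$ is at $i$ can secure utility $Hy_i-m$ and has total value at most $H+m$. She pays at most $H(1-y_i)+2m$. These types contribute at most $\frac14\sum_i(1-y_i)+o(1)$. Types with two or more values $H$ contribute at most $n^3/H=o(1)$.

The terms involving $y$ cancel, leaving revenue at most $(1.005+o(1))m$. Since $1.005<0.95\cdot17/16$, the theorem follows. ∎
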